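\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Pw}{\mathrm P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\Rg}{\mathrm R}
\newcommand{\I}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\dimh}{\dim_{\rm H}}
\newcommand{\dimp}{\dim_{\rm P}}
\newcommand{\Capw}{\mathrm{Cap}^\omega}
\newcommand{\capo}{\mathrm{cap}}

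\begin{document}

\title{Discrete Fractal Dimensions and Wiener's Test for Random
Conductance Models under Optimal Moment Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Rg$ be the range of the random walk among stationary ergodic
conductances $\{\mu_e\}$ on $\Z^d$, $d\ge3$. We prove that the discrete
Hausdorff and packing dimensions of $\Rg$ equal $2$ almost surely as soon as
$\mu_e$ and $1/\mu_e$ are integrable, and that neither moment can be lowered.
Under the same hypothesis, a given set $A$ is visited at arbitrarily large
times exactly when it satisfies Wiener's test for the simple random walk, and
$\dimh(\Rg\cap A)=(\dimh A-d+2)^+$. These conclusions also hold, with no
moment condition, for every supercritical law of i.i.d.\ conductances and for
every law of the traps in Bouchaud's model. The method yields in addition the
quenched invariance principle under the two first moment conditions.
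\end{abstract}

{\sc Running head}: The Range of the Degenerate Random Conductance Model

{\sc 2020 AMS Classification numbers}: 60K37, 60J45, 60F17, 28A80, 31C20.

\section{Introduction}

The discrete Hausdorff and packing dimensions $\dimh$ and $\dimp$ of Barlow
and Taylor \cite{BT89,BT92} measure the size of a subset of $\Z^d$ near
infinity. For $d\ge3$ the range of the simple random walk has dimension $2$ in
both senses \cite{BT92}, and Georgiou et al.\ \cite{GKKR} have determined the
Hausdorff dimension for every transient walk with i.i.d.\ increments. In this
paper we ask how degenerate a reversible random environment may be before the
value $2$ is lost.

Let $(\Omega,\PP)$ be a probability space with an ergodic measure preserving
action $\{\theta_x\}$ of $\Z^d$. We attach to each nearest neighbor bond
$e=\{x,y\}$ a conductance $\mu_e=\mu_{xy}\in[0,\infty)$, with
$\mu_{e+x}(\omega)=\mu_e(\theta_x\omega)$. The variable speed random walk
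(VSRW) $X$ has generator
\[
\cL u(x)=\sum_{y\sim x}\mu_{xy}\big(u(y)-u(x)\big).
\]
Its quenched law is $\Pw_x=\Pw^\omega_x$ and its range is
$\Rg=\{X_t:t\ge0\}$. The range does not depend on the holding times, so it is
also the range of the constant speed walk. We assume throughout that $d\ge3$,
and we consider three classes of environments.
\begin{itemize}
\item[(E)] \emph{Ergodic conductances:} $\mu_e>0$ and
$\EE(\mu_e+\mu_e^{-1})<\infty$ for every bond $e$.
\item[(I)] \emph{Independent conductances:} the $\mu_e$ are i.i.d., and
$\PP(\mu_e>0)$ exceeds the bond percolation threshold $p_c(d)$.
\item[(T)] \emph{Bouchaud's trap model:} $\mu_{xy}=\kappa_x^a\kappa_y^a$,
where $a\in[0,1]$ and the $\kappa_x$ are i.i.d.\ in $(0,\infty)$. The trap
model has rates $\mu_{xy}/\kappa_x$ and is a time change of $X$.
\end{itemize}
In each case the bonds of positive conductance form a unique infinite cluster
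$\cC$, which is $\Z^d$ in (E) and (T). Put $\PP_0=\PP(\,\cdot\mid0\in\cC)$.

Xiao and Zheng \cite{XZ} proved that $\dimh\Rg=\dimp\Rg=2$ for i.i.d.\
conductances with $\mu_e\ge1$, for the trap model with $\kappa_x\ge1$, and for
uniformly elliptic symmetric ergodic conductances. In these cases they also
showed that a set $A$ is transient if $\dimh A<d-2$ and recurrent if
$\dimh A>d-2$. They asked whether the lower bounds on $\mu_e$ and $\kappa_x$
are needed. Their proofs rest on the Gaussian estimates of Barlow and Deuschel
\cite{BD}, and such estimates can fail in class (I) \cite{BBHK}. For that
class, Andres et al.\ \cite{ABDH} have obtained Green's function bounds at
large distances, which we shall not need. For ergodic conductances, the theory
developed by Andres, Deuschel and Slowik \cite{ADS} and sharpened by Bella and
Sch\"affner \cite{BS} requires
\begin{equation}\label{pq}
\EE\mu_e^p+\EE\mu_e^{-q}<\infty\quad\text{for some $p,q>1$ with}\quad
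\frac1p+\frac1q<\frac2{d-1}.
\end{equation}
Its key step, the everywhere sublinearity of the corrector, can fail when
$1/p+1/q>2/(d-1)$; see Biskup et al.\ \cite{BCKW}.

To state our results, let $V_n=[-2^{n-1},2^{n-1})^d\cap\Z^d$, $S_1=V_1$ and
$S_n=V_n\setminus V_{n-1}$ for $n\ge2$. Write $\capo$ for the capacity
associated with the simple random walk, and let
\[
W(A)=\sum_{n\ge1}2^{-n(d-2)}\,\capo(A\cap S_n),\qquad A\subseteq\Z^d.
\]

\begin{theorem}\label{T1}
Assume {\rm(E)}, {\rm(I)} or {\rm(T)}. Then for $\PP_0$-almost every $\omega$,
\[
\dimh\Rg=\dimp\Rg=2,\qquad\Pw_0^\omega\text{-a.s.}
\]
\end{theorem}

\begin{theorem}\label{T2}
Assume {\rm(E)}, {\rm(I)} or {\rm(T)}, and fix $A\subseteq\Z^d$. Then for
$\PP_0$-almost every $\omega$,
\begin{equation}\label{wiener}
\Pw_0^\omega\big(X_t\in A\text{ for arbitrarily large }t\big)=
\begin{cases}0&\text{if }W(A)<\infty,\\1&\text{if }W(A)=\infty,\end{cases}
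\end{equation}
and
\begin{equation}\label{inter}
\dimh(\Rg\cap A)=\max\{\dimh A-d+2,\,0\},\qquad\Pw_0^\omega\text{-a.s.}
\end{equation}
\end{theorem}

Neither moment in (E) can be lowered, even if the conductances are bounded on
the other side.

\begin{theorem}\label{T3}
For every $d\ge3$ and $p\in(0,1)$ there are stationary ergodic environments of
each of the following kinds:
\begin{itemize}
\item[(i)] $\mu_e\ge1$, $\EE\mu_e^p<\infty$, and $\dimh\Rg<2$ almost surely;
\item[(ii)] $0<\mu_e\le1$, $\EE\mu_e^{-p}<\infty$, and $\dimh\Rg>2$ almost
surely.
\end{itemize}
\end{theorem}

\begin{remark}
(i) Cases (I) and (T) answer the two questions from \cite{XZ} mentioned above.
Theorem \ref{T2} contains the hitting criterion of that paper, because
$\dimh A<d-2$ implies $W(A)<\infty$, while $\dimh A>d-2$ makes the dimension
in \eqref{inter} positive. It also decides the critical case $\dimh A=d-2$.

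(ii) For the simple random walk, \eqref{wiener} is due to It\^o and McKean
\cite{IM}. Uchiyama \cite{U} extended it to walks with i.i.d.\ increments of
mean zero and finite variance, and case (E) is a counterpart of his theorem in
random environment. For walks with i.i.d.\ increments, the dimension of
$\Rg\cap A$ is studied in \cite{GKKR}.
\end{remark}

We do not prove a pointwise upper bound of order $|x-y|^{2-d}$ for the Green's
function. We bound instead the contribution of a set of paths whose
probability is close to one. This takes two steps. First we change time, using
a speed measure built from a maximal function, so that the heat kernel is
bounded by $ct^{-d/2}$ everywhere. The idea of such a time change is due to Ba
and Mathieu \cite{BM}, who used it for diffusions in a periodic potential.
Next we split the corrector into a function with a small Lipschitz constant
and a stationary field of finite energy, and we show that the latter is
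$o(\sqrt t)$ along the path. The second step has a further consequence.

\begin{theorem}\label{T4}
Assume {\rm(E)}. For $\PP$-almost every $\omega$, the law of
$\{n^{-1/2}X_{nt},t\ge0\}$ under $\Pw_0^\omega$ converges weakly, in the
Skorokhod topology, to that of a Brownian motion with a nonrandom and
nondegenerate covariance matrix.
\end{theorem}

The corresponding statement is known for $d\le2$ (see Biskup \cite{Bis}) and
for periodic diffusions \cite{BM}. For $d\ge3$ the best earlier moment
condition known to us is \eqref{pq}; see \cite{BS} and the recent account in
\cite{GQ}. Barlow, Burdzy and Tim\'ar \cite{BBT} showed that moments of order
less than one do not suffice.

Section 2 contains the preliminaries. Theorems \ref{T1} and \ref{T2} are
proved in Section 3, and Theorems \ref{T3} and \ref{T4} in Sections 4 and 5.

We write $|x|$ for the $\ell_\infty$ norm, $B(x,r)=\{y\in\Z^d:|y-x|\le r\}$,
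and $\#F$ for the cardinality of $F$. Constants $c,c'$ are positive, finite
and nonrandom. They may depend on $d$, on $\PP$ and on fixed exponents, and
may change from line to line. A subscript, as in $c_k$, indicates a further
dependence. Finally, $\bP=\int\PP_0(d\omega)\Pw_0^\omega$ is the joint law of
the environment and the walk, and $\bE$ is its expectation.

\section{Preliminaries}

In Sections 2 and 3 we assume (E), (I) or (T). Statements about the
environment are understood to hold $\PP$-a.s.

\subsection{Comparison with the lattice}

A random field, set, map or partition is called \emph{stationary} if it is a
measurable function of $\omega$ which commutes with translations. We often use
the mass transport identity $\EE\sum_yF(0,y)=\EE\sum_yF(y,0)$, valid for
stationary $F\ge0$.

Orient each bond in the positive coordinate direction, and let $\nabla_ef$ be
the increment of $f$ along $e$. For $f:\Z^d\to\R$ let $f_{x,r}$ be the mean of
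$f$ over $B(x,r)$. The $\ell_1$ Poincar\'e inequality for cubes reads
\begin{equation}\label{poinc}
{\rm osc}(f;x,r):=\frac1{\#B(x,r)}\sum_{y\in B(x,r)}|f(y)-f_{x,r}|
\le c\,r^{1-d}\sum_{e\subset B(x,r)}|\nabla_ef|,\qquad r\ge1.
\end{equation}
Note also that
\begin{equation}\label{means}
|f_{y,r/2}-f_{x,r}|\le c\,{\rm osc}(f;x,r)\quad\text{if }B(y,r/2)\subseteq B(x,r).
\end{equation}
For a stationary field $\xi$ on the bonds, put
$\cM\xi(x)=\sup_{r\ge1}r^{-d}\sum_{e\subset B(x,r)}|\xi_e|$. By the maximal
ergodic theorem,
\begin{equation}\label{maxi}
\PP\big(\cM\xi(0)>\lambda\big)\le c\,\lambda^{-1}\max_e\EE|\xi_e|.
\end{equation}

For $u:\cC\to\R$ and $F\subseteq\Z^d$ let
$\cE_F(u)=\sum_{e\subset F\cap\cC}\mu_e(\nabla_eu)^2$, and let
$\cE=\cE_{\Z^d}$. The next lemma allows us to treat the three classes
together. It is immediate in case (E), where we take $\pi(x)=x$,
$\rho_e=1/\mu_e$, $\ell_x=1$ and $K(x)=\{x\}$. The other cases are proved in
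the Appendix.

\begin{lemma}\label{comp}
The following stationary objects exist.
\begin{itemize}
\item[(a)] A finite-to-one map $\pi:\Z^d\to\cC$ with $\PP(\pi(0)=0)>0$,
weights $\rho_e>0$ with $\EE\rho_e<\infty$, and numbers $\ell_x\in[1,\infty)$,
such that for all $u:\cC\to\R$, $x\in\Z^d$ and $r\ge1$ the function
$\bar u=u\circ\pi$ satisfies
\begin{equation}\label{lower}
\sum_{e\subset B(x,r)}\rho_e^{-1}(\nabla_e\bar u)^2\le\cE_{B(x,\ell_xr)}(u).
\end{equation}
\item[(b)] A partition of $\Z^d$ into finite connected cells $K(x)\ni x$ such
that $\EE[(1+\mu_e^*)(\#K_e)^p]<\infty$ for all $p$. Here, for $e=\{x,y\}$,
we put $K_e=K(x)\cup K(y)$ and $\mu_e^*=\mu_e\I_{\{K(x)\ne K(y)\}}$.
\end{itemize}
\end{lemma}

For finite $F\subset\Z^d$ define
\[
\Capw(F)=\inf\big\{\cE(u):\ u:\cC\to[0,1]\text{ has finite support and }
u=1\text{ on }F\cap\cC\big\}.
\]
For $\mu\equiv1$ this is $\capo(F)$. Let $\varphi:\Z^d\to[0,1]$ have finite
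support and equal $1$ on $F$. Then $u(x)=\max_{K(x)}\varphi$ is admissible and
constant on cells, and
$(\nabla_eu)^2\le\#K_e\sum_{e'\subset K_e}(\nabla_{e'}\varphi)^2$. Hence
\[
\Capw(F)\le\sum_{e'}b_{e'}(\nabla_{e'}\varphi)^2,\qquad\text{where }\
b_{e'}=\sum_{e:\,e'\subset K_e}\mu_e^*\,\#K_e.
\]
By mass transport and Lemma \ref{comp}(b), $\EE b_e<\infty$. Taking
expectations and optimizing over $\varphi$ gives
\begin{equation}\label{Ecap}
\EE\,\Capw(F)\le c\,\capo(F).
\end{equation}

For $x\in\cC$ let $N(x)$ be the least integer
$N\ge\max\{\ell_x,\cM\rho(x),\cM b(x)\}$ such that $x$ is joined to $\pi(x)$
inside $B(x,N)$ by a path with $\sum\mu_e^{-1}\le N$. This is a stationary
field, and it is finite by \eqref{maxi}. For $r\ge1$, the Cauchy--Schwarz
inequality and \eqref{lower} give
\begin{equation}\label{CS}
\big(u(x)-\bar u(x)\big)^2\le N(x)\,\cE_{B(x,N(x))}(u),\qquad
\Big(\sum_{e\subset B(x,r)}|\nabla_e\bar u|\Big)^2
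\le N(x)\,r^d\,\cE_{B(x,N(x)r)}(u).
\end{equation}
Together with \eqref{poinc}, this yields
\begin{equation}\label{osc}
{\rm osc}(\bar u;x,r)^2\le c\,N(x)\,r^{2-d}\,\cE_{B(x,N(x)r)}(u).
\end{equation}
The choice $\varphi(y)=1\wedge(2-|y-x|/r)^+$ above shows that
\begin{equation}\label{capball}
\Capw(B(x,r))\le c\,N(x)\,r^{d-2}.
\end{equation}

\begin{lemma}\label{pseudo}
Let $F$ be a finite subset of $\{x\in\cC:N(x)\le k\}$, and let $r\ge1$ be a
power of $2$. Then
\begin{equation}\label{pp}
\sum_{x\in F}\big(u(x)-\bar u_{x,r}\big)^2\le c\,k^{d+1}r^2\,\cE_{F+B(0,kr)}(u).
\end{equation}
If $u$ has finite support, then
$\sum_{x\in F}u(x)^2\le c\,k^{d+1}(\#F)^{2/d}\,\cE(u)$.
\end{lemma}

\begin{proof}
Since $\bar u_{x,1/2}=\bar u(x)$, we have
\[
u(x)-\bar u_{x,r}=u(x)-\bar u(x)+\sum_{s=1,2,4,\dots,r}
(\bar u_{x,s/2}-\bar u_{x,s}).
\]
A bond lies in at most $c(ks)^d$ of the cubes $B(x,ks)$. By \eqref{means} and
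\eqref{osc}, the term with index $s$ therefore has $\ell_2(F)$ norm at most
$cs\,(k^{d+1}\cE_{F+B(0,kr)}(u))^{1/2}$. By \eqref{CS}, $u-\bar u$ satisfies
the same bound with $s=1$. Summing over $s$ proves \eqref{pp}.

If $u$ has finite support, so does $\bar u$, and $\bar u_{x,s}\to0$ as
$s\to\infty$. Telescoping over $s=2r,4r,\dots$ and using $d\ge3$, we get
$\bar u_{x,r}^2\le ckr^{2-d}\cE(u)$ for $x\in F$. Combine this with
\eqref{pp}, taking $r$ of order $(\#F)^{1/d}$.
\end{proof}

\subsection{A time change of the VSRW}

Put $w(x)=N(x)^{-3(d+3)}\le1$ for $x\in\cC$, and $w=0$ off $\cC$. We also
regard $w$ as a measure. Let $Y$ be the minimal Markov chain on $\cC$ with
generator $w^{-1}\cL$, and let $p_t(x,y)=\Pw_x(Y_t=y)/w(y)$ be its symmetric
heat kernel. We couple the two walks so that
\begin{equation}\label{clock}
X_t=Y_{A_t},\qquad A_t=\int_0^tw(X_s)\,ds\le t.
\end{equation}

\begin{lemma}\label{nash}
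The chain $Y$ does not explode, and $p_t(x,y)\le c\,t^{-d/2}$ for all
$x,y\in\cC$ and $t>0$.
\end{lemma}

\begin{proof}
Let $\mu^*(x)=\sum_{e\ni x}\mu_e^*$. The expected number of jumps between
different cells before time $t$ is $\int_0^t\sum_xp_s(0,x)\mu^*(x)\,ds$. By
mass transport, its product with $w(0)$ has mean at most
$t\,\EE\mu^*(0)<\infty$. Since cells are finite, there is no explosion.

Let $u\ge0$ have finite support $F$, and let $\|\cdot\|_p$ be the norm of
$\ell_p(w)$. Apply Lemma \ref{pseudo} to each set $F\cap\{N=k\}$. As
$1-2/d\ge1/3$, we obtain
\[
\|u\|_2^2\le c\sum_{k\ge1}k^{d+1}k^{-3(d+3)(1-2/d)}\,w(F)^{2/d}\cE(u)
\le c\,w(F)^{2/d}\cE(u).
\]
We apply this to $(u-\lambda)^+$, whose support has measure at most
$\|u\|_1/\lambda$, and we use $u^2\le4((u-\lambda)^+)^2+2\lambda u$. The
choice $\lambda=\|u\|_2^2/(4\|u\|_1)$ gives the Nash inequality
$\|u\|_2^{2+4/d}\le c\,\cE(u)\|u\|_1^{4/d}$.

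Let $p^F$ be the kernel killed outside a finite set $F$, and put
$\phi(t)=\|p_t^F(x,\cdot)\|_2^2$. Then
$\phi'=-2\cE(p_t^F(x,\cdot))\le-c\phi^{1+2/d}$, so $\phi(t)\le ct^{-d/2}$. The
semigroup property and the Cauchy--Schwarz inequality give the same bound for
$p_{2t}^F(x,y)$. Now let $F\uparrow\cC$.
\end{proof}

In particular the walk is transient, and $\Rg$ is the range of $Y$. The
Green's function $g(x,y)=\int_0^\infty p_t(x,y)\,dt$ satisfies
$-\cL g(\cdot,y)=\I_{\{y\}}$. For finite $F\subset\cC$, the equilibrium
measure ${\rm eq}_F(y)=\I_F(y)\sum_{v\sim y}\mu_{yv}\Pw_v(Y\text{ never visits }F)$
has the standard properties
\begin{equation}\label{eqm}
\Pw_x(Y\text{ visits }F)=\sum_yg(x,y)\,{\rm eq}_F(y),\qquad
\sum_y{\rm eq}_F(y)=\Capw(F).
\end{equation}

Let $\bQ$ be the probability measure whose density with respect to $\bP$ is
proportional to $w(0)$. The two measures have the same null sets. By mass
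transport and the symmetry of $p_t$, the process $\theta_{Y_t}\omega$ is
stationary and reversible under $\bQ$, and it is jointly stationary with the
increments of $Y$.

\subsection{Discrete fractal dimensions}

We use the definitions of \cite{BT92}. Let $s(Q)=(\#Q)^{1/d}$ be the side of a
lattice cube $Q$. For $\alpha>0$ set
\[
\nu_\alpha(A,S_n)=\min\Big\{\sum_i\big(2^{-n}s(Q_i)\big)^\alpha:\
A\cap S_n\subseteq\bigcup_iQ_i\Big\},\qquad
m_\alpha(A)=\sum_{n\ge1}\nu_\alpha(A,S_n).
\]
Then $\dimh A=\inf\{\alpha:m_\alpha(A)<\infty\}$. Next, let
$\tau_\alpha(A,S_n,\ep)$ be the maximum of $\sum_i(2^{-n}s(Q_i))^\alpha$ over
families of disjoint cubes centered in $A\cap S_n$ with
$s(Q_i)\le2^{(1-\ep)n}$. Then
\[
\dimp A=\inf\Big\{\alpha:\ \sum_n\tau_\alpha(A,S_n,\ep)<\infty
\text{ for all }\ep\in(0,1)\Big\}.
\]
We need two facts from \cite{BT92}. The first is that $\dimh A\le\dimp A$. The
second is the discrete Frostman lemma \cite[Theorem 4.2]{BT92}: there is a
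measure $\sigma_n$ on $A\cap S_n$ with
\begin{equation}\label{frost}
\sigma_n(S_n)\ge\nu_\alpha(A,S_n),\qquad
\sigma_n(B(x,r))\le c\,(2^{-n}r)^\alpha\quad\text{for all $x$ and all }r\ge1.
\end{equation}
We also recall that $\capo(Q)\le c\,s(Q)^{d-2}$ for every cube $Q$, and that
every nonzero measure $\sigma$ on a finite set $F$ satisfies
\begin{equation}\label{energy}
\capo(F)\ge c\,\sigma(F)^2\Big/\sum_{x,y}
\frac{\sigma(x)\sigma(y)}{(1+|x-y|)^{d-2}}.
\end{equation}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

The upper bounds come from the hitting estimate of Section 3.2. The recurrence
part of \eqref{wiener} comes from a weak Harnack inequality. The lower bounds
on dimensions then follow by applying \eqref{wiener} to an independent random
set.

\subsection{Harmonic coordinates along the path}

We first recall the usual construction of the corrector; compare \cite{MP}. A
\emph{cocycle} is a random function $\psi:\cC\to\R$, defined up to an additive
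constant, whose increments $\psi(y)-\psi(x)$ are stationary. When $0\in\cC$ we
normalize it by $\psi(0)=0$. The cocycles with
\[
\|\psi\|^2:=\EE\Big[\I_{\{0\in\cC\}}\sum_{e\ni0}\mu_e(\nabla_e\psi)^2\Big]<\infty
\]
form a Hilbert space. A stationary field $f$ on $\cC$ defines a cocycle
$Df=f-f(0)$. Let $\mathcal H$ be the closure of
$\{Df:f\text{ bounded},\ \|Df\|<\infty\}$.

Let $z(x)\in\R^d$ be the barycenter of $K(x)$, so that $z(x)=x$ in case (E).
By Lemma \ref{comp}(b), the coordinates of $z-z(0)$ are cocycles of finite
norm. By the same lemma and the Borel--Cantelli lemma, $|z(x)-x|=o(|x|)$. Let
$\chi_i$ be the orthogonal projection of $z_i-z_i(0)$ onto $\mathcal H$, and
put
\[
\Phi=z-z(0)-\chi.
\]
Suppose that $f$ is bounded and vanishes at every site whose total conductance
exceeds some constant. Then $Df\in\mathcal H$, and mass transport gives
$0=\langle\Phi_i,Df\rangle=-2\EE[\I_{\{0\in\cC\}}f(0)\cL\Phi_i(0)]$. It
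follows that $\cL\Phi=0$ on $\cC$.

The following lemma is a stationary version of the Lipschitz truncation of
Sobolev functions, as used for instance in \cite{AF}.

\begin{lemma}\label{trunc}
For each $i$ and $\ep>0$ there is a finite stationary field $f$ on $\cC$ such
that $\|Df\|<\infty$ and, on $\{0\in\cC\}$,
\[
|\chi_i(x)-Df(x)|\le\ep\,|z(x)-z(0)|\qquad\text{for all }x\in\cC.
\]
\end{lemma}

\begin{proof}
Given $\delta>0$, choose a bounded stationary $f_0$ such that
$\psi=\chi_i-Df_0$ has $\|\psi\|\le\delta$. The gradient of
$\bar\psi=\psi\circ\pi$ is stationary. Fix $k_0$ with
$\PP(0\in\cC,\,N(0)\le k_0)>0$. Apply the second inequality in \eqref{CS} at a
point with $N(x)\le k_0$, divide by $r^{2d}$, and let $r\to\infty$. The ergodic
theorem gives $\EE|\nabla_e\bar\psi|\le c\delta$. By \eqref{maxi} and
ergodicity, for a suitable $c'$ the stationary set
\[
H=\{x\in\Z^d:\cM(\nabla\bar\psi)(x)\le c'\delta\}
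\]
is almost surely nonempty.

For $x\in H$ and $r\ge1$, \eqref{poinc} gives
${\rm osc}(\bar\psi;x,r)\le c\delta r$. Telescoping with \eqref{means} then
gives $|\bar\psi(x)-\bar\psi_{x,r}|\le c\delta r$. If $x,y\in H$ and
$r=|x-y|\ge1$, we also have $|\bar\psi_{y,r}-\bar\psi_{x,2r}|\le c\delta r$ by
\eqref{means}. Thus $\bar\psi$ is $c\delta$-Lipschitz on $H$. We take $\delta$
so small that $c\delta\le\ep$. Then
\[
\lambda(v)=\inf_{y\in H}\big\{\bar\psi(y)+\ep|v-y|\big\},\qquad v\in\R^d,
\]
is finite and $\ep$-Lipschitz. Define
\[
f_1(x)=\psi(x)-\lambda(z(x))
=\sup_{y\in H}\big\{\psi(x)-\psi(\pi(y))-\ep|z(x)-y|\big\},\qquad x\in\cC.
\]
The last expression involves only increments of $\psi$ and relative positions,
so $f_1$ is a stationary field. Moreover
$|\nabla_ef_1|\le|\nabla_e\psi|+\ep|\nabla_ez|$, whence $\|Df_1\|<\infty$.
With $f=f_0+f_1$ we have $\chi_i(x)-Df(x)=\lambda(z(x))-\lambda(z(0))$.
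\end{proof}

We have no information on the integrability of $f$ itself. The next lemma
needs none.

\begin{lemma}\label{small}
If $f$ is a finite stationary field on $\cC$ with $\|Df\|<\infty$, then
$f(Y_t)/\sqrt t\to0$, $\bP$-a.s.
\end{lemma}

\begin{proof}
We work under $\bQ$ and use the forward--backward decomposition of Lyons and
Zheng \cite{LZ}. The local martingale
$M_t=f(Y_t)-f(Y_0)-\int_0^t(w^{-1}\cL f)(Y_s)\,ds$ satisfies
$\bE_\bQ\langle M\rangle_T=cT\|Df\|^2$. Let $\widehat M$ be the same
functional of the reversed path $\{Y_{T-t},\,t\le T\}$. By reversibility its
right continuous version has the law of $M$, and
\[
2\big(f(Y_t)-f(Y_0)\big)=M_t-(\widehat M_T-\widehat M_{T-t}).
\]
Doob's inequality now gives
\begin{equation}\label{LZ}
\bE_\bQ\sup_{t\le T}|f(Y_t)-f(Y_0)|^2\le c\,T\,\|Df\|^2.
\end{equation}

Fix $\delta>0$ and let $f_n=(|f|-\delta2^n)^+\wedge\delta2^n$. The intervals
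$(\delta2^n,\delta2^{n+1})$ are disjoint, so
$\sum_n|\nabla_ef_n|\le|\nabla_ef|$ and hence
$\sum_n\|Df_n\|^2\le\|Df\|^2$. Applying \eqref{LZ} to $f_n$, we get
\[
\sum_{n\ge1}\bQ\Big(\sup_{t\le4^n}|f_n(Y_t)-f_n(Y_0)|\ge\delta2^n\Big)
\le c\,\delta^{-2}\|Df\|^2<\infty.
\]
Since $f_n(Y_0)=0$ for large $n$, almost surely
$\sup_{t\le4^n}|f(Y_t)|\le\delta2^{n+1}$ for all large $n$. As $\delta$ is
arbitrary, the lemma follows.
\end{proof}

Lemmas \ref{trunc} and \ref{small}, together with $|z(x)-x|=o(|x|)$, yield the
following.

\begin{proposition}\label{sub}
$\bP$-a.s., for every $\ep>0$ there is a finite random $C_\ep$ such that
\[
|\Phi(Y_t)-Y_t|\le\ep\big(|Y_t|+\sqrt t\big)+C_\ep\qquad\text{for all }t\ge0.
\]
\end{proposition}

\subsection{Hitting probability estimates}

Consider the additive functional
\[
\Gamma_t=\sum_{s\le t}|\Phi(Y_s)-\Phi(Y_{s-})|^2+
\int_0^t\sum_{y\sim Y_s}\frac{\mu_{Y_sy}}{w(Y_s)}\,|\Phi(y)-\Phi(Y_s)|^2\,ds.
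\]
It is unchanged when the path on $[0,t]$ is reversed. For all $x\in\cC$ and
$\lambda,v,t>0$ we have
\begin{equation}\label{expo}
\Pw_x\Big(\sup_{s\le t}|\Phi(Y_s)-\Phi(x)|\ge\lambda,\ \Gamma_t\le v\Big)
\le2d\,e^{-\lambda^2/(2v)}.
\end{equation}
This is a known martingale inequality; see \cite{BJY}. To check it, note that
$\cL\Phi=0$ and that $e^{u-u^2/2}\le1+u+u^2/2$ for all real $u$. Therefore
$\exp\{\beta(\Phi_i(Y_t)-\Phi_i(x))-\beta^2\Gamma_t/2\}$ is a positive
supermartingale for every $\beta\in\R$. Its maximal inequality with
$\beta=\pm\lambda/v$ gives \eqref{expo}.

The paths that we keep are those for which
\[
\Lambda=\sup_{t>0}\ \max\Big\{\frac{\Gamma_t}t,\
\frac{|Y_t-Y_0|}{|\Phi(Y_t)-\Phi(Y_0)|+\sqrt t}\Big\}
\]
is not too large. Since $\bE_\bQ\Gamma_1<\infty$, the ergodic theorem bounds
the first ratio as $t\to\infty$. Proposition \ref{sub} bounds the second. Both
are bounded on bounded time intervals, because $Y$ waits a positive time
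before its first jump and does not explode. By stationarity we conclude that
\begin{equation}\label{Lam}
\Pw_x(\Lambda<\infty)=1\qquad\text{for all }x\in\cC.
\end{equation}

\begin{proposition}\label{hit}
For all $k\ge1$, $n\ge2$ and $F\subseteq S_n$,
\[
\bP\big(\Rg\cap F\ne\emptyset,\ \Lambda\le k\big)\le c_k\,2^{-n(d-2)}\,\capo(F).
\]
\end{proposition}

\begin{proof}
Fix $\omega$ with $0\in\cC$, and put
$q_t(y)=\Pw_0(Y_t=y,\ \Gamma_t\le kt)/w(y)$. If $Y_t=y$, then either
$|\Phi(Y_{t/2})|\ge|\Phi(y)|/2$ or $|\Phi(Y_{t/2})-\Phi(y)|\ge|\Phi(y)|/2$. In
the first case we use \eqref{expo} on $[0,t/2]$, and then the Markov property
and Lemma \ref{nash}. Time reversal turns the second case into the first, for
the walk from $y$ to $0$. Hence
\[
q_t(y)\le c\,t^{-d/2}\exp\big(-|\Phi(y)|^2/(8kt)\big).
\]

Let $F'=F\cap\cC$. Suppose that $\Lambda\le k$ and that $Y$ leaves $F'$ for
the last time at time $t$, from the site $y$. Then $\Gamma_{t-}\le kt$ and
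$|y|\le k(|\Phi(y)|+\sqrt t)$. Jumps from $y$ after which $F'$ is never
visited occur at rate ${\rm eq}_{F'}(y)/w(y)$. The last exit decomposition
thus gives
\[
\Pw_0(\Rg\cap F\ne\emptyset,\ \Lambda\le k)\le\sum_y{\rm eq}_{F'}(y)
\int_0^\infty q_t(y)\,\I_{\{|y|\le k(|\Phi(y)|+\sqrt t)\}}\,dt.
\]
Where the indicator is nonzero, $|\Phi(y)|^2/t\ge|y|^2/(2k^2t)-1$. So the
integral is at most
\[
c\int_0^\infty t^{-d/2}e^{-|y|^2/(16k^3t)}\,dt=c_k|y|^{2-d}\le c_k2^{-n(d-2)}.
\]
By \eqref{eqm} the quenched probability is at most $c_k2^{-n(d-2)}\Capw(F)$.
We average over $\omega$ and use \eqref{Ecap}.
\end{proof}

\subsection{A weak Harnack inequality and a zero-one law}

Define the stationary sets of good points
\[
G_k=\{x\in\cC:\ N(x)\le k,\ \Pw_x(\Lambda>k)\le1/8\}.
\]
By \eqref{Lam} they increase to $\cC$. Let $x\in G_k$, $r\ge1$ and
$t=\delta_kr^2$, where $\delta_k\le(2k)^{-2}$. If $\Lambda\le k$ and $Y$
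leaves $B(x,r)$ by time $t$, then $\Gamma_t\le kt$ and
$\sup_{s\le t}|\Phi(Y_s)-\Phi(x)|\ge r/(2k)$. By \eqref{expo} we can fix a
nonrandom $\delta_k>0$ so small that
\begin{equation}\label{exit}
\Pw_x\big(Y\text{ leaves $B(x,r)$ by time }\delta_kr^2\big)\le1/4.
\end{equation}
Suppose now that $v:\cC\to[0,1]$ satisfies $\cL v\ge0$ on $B(x,r)\cap\cC$.
Optional stopping, \eqref{exit} and Lemma \ref{nash} give the mean value
inequality
\begin{equation}\label{mean}
v(x)\le\frac14+c_k\,r^{-d}\sum_{y\in B(x,r)}v(y)w(y).
\end{equation}

\begin{lemma}\label{harnack}
Let $x\in G_k$, $r\ge1$ and $\eta>0$. Suppose that $u>0$ and $\cL u\le0$ on
$\cC$, and that $w(\{u\ge1\}\cap B(x,r))\ge\eta r^d$. Then
$u(x)\ge c_{k,\eta}$.
\end{lemma}

\begin{proof}
At the cost of replacing $\eta$ by $2^{-d}\eta$, we may assume that $r$ is a
power of $2$. We begin with Moser's estimate for $h=\log u$. Let $\varphi$ be
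admissible for $\Capw(B(x,s))$. Since $\cL u\le0$,
\[
0\le\sum_e\mu_e\nabla_eu\,\nabla_e(\varphi^2/u)
=\sum_{\{y,y'\}}\mu_{yy'}\Big(\varphi(y)^2+\varphi(y')^2
-\varphi(y)^2\frac{u(y')}{u(y)}-\varphi(y')^2\frac{u(y)}{u(y')}\Big).
\]
Each bracket is at most $(\varphi(y)-\varphi(y'))^2$. For a bond $e$ in
$B(x,s)$ it equals $2-2\cosh\nabla_eh\le-(\nabla_eh)^2$. Therefore, by
\eqref{capball},
\begin{equation}\label{log}
\cE_{B(x,s)}(h)\le\Capw(B(x,s))\le c\,k\,s^{d-2}\qquad\text{for all }s\ge1.
\end{equation}

Put $h_*=\bar h_{x,2r}$. We claim that for each $\ep>0$ there is a nonrandom
$T=T(k,\ep)$ with
\begin{equation}\label{conc}
w\big(\{|h-h_*|>T\}\cap B(x,r)\big)\le\ep r^d.
\end{equation}
By \eqref{means}, \eqref{osc} and \eqref{log}, we have
$|\bar h_{y,r}-h_*|\le c_k$ for all $y\in B(x,r)$. The points of $B(x,r)$ with
$N(y)>j$ have total weight at most $(3r)^d/j$. The sum of
$(h(y)-\bar h_{y,r})^2$ over the remaining points of $B(x,r)\cap\cC$ is at
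most $c_{j,k}r^d$, by \eqref{pp} and \eqref{log}. Choosing first $j$ and then
$T$ large, we get \eqref{conc} from Chebyshev's inequality.

Take $\ep<\eta$. Then some point with $h\ge0$ satisfies $|h-h_*|\le T$, so
$h_*\ge-T$. The function $v=(1-e^{2T}u)^+$ satisfies $\cL v\ge0$, and it
vanishes wherever $|h-h_*|\le T$. By \eqref{mean} and \eqref{conc},
$v(x)\le1/4+c_k\ep\le1/2$ for $\ep$ small enough. Hence $u(x)\ge e^{-2T}/2$.
\end{proof}

\begin{cor}\label{conseq}
\begin{itemize}
\item[(a)] For distinct $x,y\in G_k$ we have $g(x,y)\ge c_k|x-y|^{2-d}$.
\item[(b)] Suppose that $0<u\le1$ and $\cL u\le0$ on $\cC$, and that
$\Pw_x(u(Y_t)\to0)>0$ for some $x\in\cC$. Then
$r^{-d}\sum_{B(0,r)}uw\to0$ as $r\to\infty$.
\item[(c)] For every $A\subseteq\Z^d$, the function
$h_A(x)=\Pw_x(\#(\Rg\cap A)=\infty)$ is identically $0$ or identically $1$ on
$\cC$.
\end{itemize}
\end{cor}

\begin{proof}
(a) Let $r=|x-y|$, $t=\delta_kr^2$ and
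$f=\int_{t/2}^tp_s(x,\cdot)\,ds\le g(x,\cdot)$. Then $f\le c_kr^{2-d}$ by
Lemma \ref{nash}, and $\sum_{B(x,r)}fw\ge3t/8$ by \eqref{exit}. Since
$w(B(x,r))\le(3r)^d$, the points of $B(x,r)$ with $f\ge t(3r)^{-d}/8$ have
weight at least $c_k'r^d$. Apply Lemma \ref{harnack} in $B(y,2r)$ to a
multiple of $g(x,\cdot)$.

(b) Choose $k$ with $x\in G_k$. By the Poincar\'e recurrence theorem under
$\bQ$ and translation invariance, the walk from $x$ visits $G_k$ at
arbitrarily large times. Hence $\inf_{G_k}u=0$. If the conclusion fails, there
is $\eta>0$ such that $w(\{u\ge\eta\}\cap B(0,r))\ge\eta r^d$ for arbitrarily
large $r$. Given $y\in G_k$, take such an $r\ge|y|$ and apply Lemma
\ref{harnack} to $u/\eta$ in $B(y,2r)$. This gives $\inf_{G_k}u>0$, a
contradiction.

(c) We have $\cL h_A=0$, and by martingale convergence $h_A(Y_t)$ tends to the
indicator of $\{\#(\Rg\cap A)=\infty\}$. If (c) fails, then $0<h_A<1$ on
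$\cC$, and (b) applies to both $h_A$ and $1-h_A$. It follows that
$r^{-d}w(B(0,r))\to0$, contrary to the ergodic theorem.
\end{proof}

\subsection{A criterion for recurrence}

\begin{lemma}\label{rec}
For $\PP$-almost every $\omega$, the following holds for all $k$ and all
$A\subseteq G_k$. If $\sum_n2^{-n(d-2)}\Capw(A\cap S_n)=\infty$, then
$h_A\equiv1$.
\end{lemma}

\begin{proof}
Suppose that $A\ne\emptyset$ and $h_A\equiv0$. We show that the series
converges. Let $u(x)=\Pw_x(Y\text{ visits }A)$. The measure $\sigma=-\cL u$ is
nonnegative and carried by $A$, and the Riesz decomposition gives
$\sum_yg(\cdot,y)\sigma(y)\le u\le1$. Evaluating this at a point of $G_k$ and
using Corollary \ref{conseq}(a), we get
\begin{equation}\label{charge}
\sum_y(1+|y|)^{2-d}\sigma(y)<\infty.
\end{equation}

By transience the walk eventually stays out of $A$, so $u(Y_t)\to0$ by
L\'evy's zero-one law. Thus $\sum_{B(0,r)}uw=o(r^d)$ by Corollary
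\ref{conseq}(b). Put
\[
u_n=\sum_{y\in B(0,2^{n+1})}g(\cdot,y)\sigma(y).
\]
Then $0\le u-u_n\le u$, and $\cL(u-u_n)=0$ on $B(0,2^{n+1})\cap\cC$. Apply
\eqref{mean} to $u-u_n$, with $r=2^n$, at the points of $A\cap S_n$. For all
large $n$ it shows that $u-u_n\le1/2$ on $A\cap S_n$, that is, $u_n\ge1/2$
there. Integrating against ${\rm eq}_{A\cap S_n}$ and using \eqref{eqm}, we
find
\[
\Capw(A\cap S_n)\le2\,\sigma\big(B(0,2^{n+1})\big).
\]
The series therefore converges by \eqref{charge}.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of \eqref{wiener}]
By transience, the event in \eqref{wiener} is almost surely the event that
$\Rg\cap A$ is infinite. If $W(A)<\infty$, then Proposition \ref{hit} and the
Borel--Cantelli lemma show that $\Rg\cap A$ is $\bP$-a.s.\ finite on
$\{\Lambda\le k\}$. By \eqref{Lam} it is $\bP$-a.s.\ finite.

Now let $W(A)=\infty$, and write $A_n=A\cap S_n$ and $\gamma_n=2^{-n(d-2)}$.
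Let $\sigma_n$ and $\varphi_n$ be the equilibrium measure and potential of
$A_n$ for $\mu\equiv1$. They are nonrandom, and
$\sigma_n(A_n)=\sum_e(\nabla_e\varphi_n)^2=\capo(A_n)$. Put
\[
H_k=\{x\in G_k:\pi(x)=x\},\qquad D_n=\sum_e\rho_e(\nabla_e\varphi_n)^2.
\]
If $u$ is admissible for $\Capw(A_n\cap G_k)$, then \eqref{lower} gives
\[
\sigma_n(H_k)\le\sum_x\sigma_n(x)\bar u(x)
=\sum_e\nabla_e\varphi_n\nabla_e\bar u\le\big(D_n\,\cE(u)\big)^{1/2}.
\]
Taking the infimum over $u$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{three}
\Big(\sum_{n\le J}\gamma_n\sigma_n(H_k)\Big)^2\le
\Big(\sum_{n\le J}\gamma_nD_n\Big)
\Big(\sum_{n\le J}\gamma_n\Capw(A_n\cap G_k)\Big).
\end{equation}
Let $W_J=\sum_{n\le J}\gamma_n\capo(A_n)$ and $\delta>0$. The first sum in
\eqref{three} lies in $[0,W_J]$ and has mean $\PP(0\in H_k)W_J$. Hence it is
at least $\delta W_J$ with probability at least $\PP(0\in H_k)-\delta$. The
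second sum has mean at most $cW_J$, so it exceeds $cW_J/\delta$ with
probability at most $\delta$. Thus the third sum is at least $\delta^3W_J/c$
with probability at least $\PP(0\in H_k)-2\delta$. Let $J\to\infty$, then
$\delta\to0$, then $k\to\infty$. Lemma \ref{rec}, applied to $A\cap G_k$,
yields
\[
\PP(h_A\equiv1)\ge\PP(\pi(0)=0)>0.
\]
In case (E) we have $\PP(\pi(0)=0)=1$, and the proof is complete.

In cases (I) and (T), let $\Omega_n$ be the event that, from some starting
point, the walk has positive probability of avoiding $B(0,n)$ and visiting
infinitely many points of $A$. These events decrease, and $\Omega_n$ depends
only on the bonds not contained in $B(0,n)$. So $\bigcap_n\Omega_n$ is a tail
event of the underlying i.i.d.\ field. By transience, the uniqueness of $\cC$
and Corollary \ref{conseq}(c), it coincides almost surely with
$\{h_A\equiv1\}$. Kolmogorov's zero-one law gives $\PP(h_A\equiv1)=1$.
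\end{proof}

To pass from \eqref{wiener} to dimensions we use fractal percolation,
following Peres \cite{Pe} and, in the discrete setting, \cite{GKKR}. Below,
$0/0=0$.

\begin{lemma}\label{perc}
Let $\beta>0$, let $\sigma_n$ be a nonrandom measure on $A\cap S_n$, and put
\[
I_n=\sum_{x,y}\sigma_n(x)\sigma_n(y)\Big(\frac{2^n}{1+|x-y|}\Big)^{d-2+\beta}.
\]
If $\sum_n\sigma_n(S_n)^2/I_n=\infty$, then $m_\beta(\Rg\cap A)=\infty$,
$\bP$-a.s.
\end{lemma}

\begin{proof}
Subdivide $V_n$ dyadically, and keep each cube of side $2^j$, $0\le j<n$, with
probability $2^{-\beta}$. These choices are independent for different cubes
and different $n$, and independent of the environment and the walk. Let
$Z\cap S_n$ consist of the points of $S_n$ all of whose $n$ cubes are kept.
For $x,y\in S_n$,
\[
P(x\in Z)=2^{-n\beta},\qquad P(x,y\in Z)\le2^{-n\beta}(1+|x-y|)^{-\beta}.
\]
Apply \eqref{energy} to the measure $2^{n\beta}\I_Z\sigma_n$, and use the
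inequality $E(\xi^2/\zeta)\ge(E\xi)^2/E\zeta$. This gives
\[
E\big[2^{-n(d-2)}\capo(A\cap Z\cap S_n)\big]\ge c\,\sigma_n(S_n)^2/I_n.
\]
The variables in brackets are independent and uniformly bounded, so
$W(A\cap Z)=\infty$ almost surely. By \eqref{wiener} and Fubini's theorem, for
$\bP$-almost every realization of $\Rg$ the set $\Rg\cap A\cap Z$ is almost
surely infinite.

On the other hand, a cube $Q$ meets $Z\cap S_n$ with probability at most
$c(2^{-n}s(Q))^\beta$. By the Borel--Cantelli lemma, any fixed set $F$ with
$m_\beta(F)<\infty$ has almost surely finite intersection with $Z$. Hence
$m_\beta(\Rg\cap A)=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For $0\le j\le n$, let $M_{n,j}$ be the number of dyadic cubes of side $2^j$
which meet $\Rg\cap S_n$. By Proposition \ref{hit},
\[
\bE[M_{n,j};\Lambda\le k]\le c_k\,2^{(n-j)d}\,2^{(j-n)(d-2)}=c_k\,2^{2(n-j)}.
\]
A family of disjoint cubes centered in $\Rg\cap S_n$ has at most $cM_{n,j}$
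members with side in $[2^j,2^{j+1})$. Therefore, for $\alpha>2$ and
$\ep\in(0,1)$,
\[
\bE[\tau_\alpha(\Rg,S_n,\ep);\Lambda\le k]
\le c_k\sum_{j\le(1-\ep)n}2^{-(\alpha-2)(n-j)}\le c_k\,2^{-(\alpha-2)\ep n}.
\]
This is summable in $n$. Taking $\alpha$ and $\ep$ rational and using
\eqref{Lam}, we obtain $\dimp\Rg\le2$, $\bP$-a.s.

For the lower bound, apply Lemma \ref{perc} with $A=\Z^d$, $\beta=2$ and
$\sigma_n$ the uniform probability measure on $S_n$. Then
$I_n\le c\sum_{|y|\le2^n}(1+|y|)^{-d}\le cn$. Hence $m_2(\Rg)=\infty$ and
$\dimh\Rg\ge2$, $\bP$-a.s.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
It remains to prove \eqref{inter}. Let $\alpha>\max\{\dimh A,d-2\}$ and
$\beta=\alpha-d+2$. From an optimal cover for $\nu_\alpha(A,S_n)$, retain only
the cubes which meet $\Rg\cap S_n$. Proposition \ref{hit} gives
\[
\bE[\nu_\beta(\Rg\cap A,S_n);\Lambda\le k]\le c_k\,\nu_\alpha(A,S_n),
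\]
which is summable in $n$. So $\dimh(\Rg\cap A)\le\beta$, $\bP$-a.s.

Conversely, let $\beta>0$ and $d-2+\beta<\alpha<\dimh A$, and take $\sigma_n$
as in \eqref{frost}. Summing over dyadic annuli around $x$ gives
$I_n\le c\,\sigma_n(S_n)$. Thus
$\sum_n\sigma_n(S_n)^2/I_n\ge c\,m_\alpha(A)=\infty$, and Lemma \ref{perc}
shows that $\dimh(\Rg\cap A)\ge\beta$, $\bP$-a.s.
\end{proof}

\section{Proof of Theorem \ref{T3}}

\begin{proof}[Proof of (i)]
We use the layered model studied in \cite{DF}. Choose $\gamma$ with
$\max\{p,1/2\}<\gamma<1$. Let $\{\zeta(v),v\in\Z^{d-1}\}$ be i.i.d.\ with
$\PP(\zeta(v)>s)=s^{-\gamma}$ for $s\ge1$. Give conductance $\zeta(v)$ to
every bond of the line $\Z\times\{v\}$, and conductance $1$ to all other
bonds. This environment is stationary and ergodic, and $\EE\mu_e^p<\infty$.

The last $d-1$ coordinates of $X$ follow a simple random walk $v_0,v_1,\dots$
with i.i.d.\ exponential holding times $\xi_0,\xi_1,\dots$, all independent of
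$\zeta$. During the $k$th holding time the first coordinate covers the set
\[
J_k=\{U_t:T_k\le t\le T_{k+1}\},\qquad T_k=\sum_{j<k}\xi_j\zeta(v_j),
\]
where $U$ is an independent continuous time simple random walk on $\Z$.

Fix $\eta\in(1/2,1/(2\gamma))$, so that $\eta<1$. Since $d-1\ge2$, almost
surely $\#\{v_0,\dots,v_{k-1}\}\ge ck/\log k$ for large $k$ \cite{DE}. The
terms $\xi_j\zeta(v_j)$ that correspond to first visits are i.i.d., with tail
at least $cs^{-\gamma}$ for $s\ge1$. By the Borel--Cantelli lemma, for each
$\delta>0$ the largest of the first $n$ of them eventually exceeds
$n^{1/\gamma-\delta}$. Hence the events
$E_K=\{T_k\ge k^{2\eta}\text{ for all }k\ge K\}$ increase to an event of
probability one.

Condition on $\zeta$, $v$ and $\xi$. The set $J_k-U_{T_k}$ is then independent
of $U_{T_k}$ and has mean size at most $c(1+\sqrt{\xi_k\zeta(v_k)})$, while
$U_{T_k}$ takes any given value with probability at most $cT_k^{-1/2}$.
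Without the conditioning, $\sqrt{\xi_k\zeta(v_k)}$ is independent of $v_k$ and
has finite mean, because $\gamma>1/2$. Also
$\bP(|v_k|\le r)\le c(1\wedge r^2/k)$. Therefore, for $r\ge1$,
\[
\bE\Big[\sum_{k\ge K}\#\big((J_k\times\{v_k\})\cap B(0,r)\big);\,E_K\Big]
\le c\,r\sum_{k\ge1}k^{-\eta}\Big(1\wedge\frac{r^2}k\Big)\le c\,r^{3-2\eta}.
\]
The indices $k<K$ contribute finitely many points to $\Rg$. Since
$\nu_\alpha(F,S_n)\le2^{-n\alpha}\#(F\cap S_n)$, we conclude that
$\dimh\Rg\le3-2\eta<2$ almost surely.
\end{proof}

\begin{proof}[Proof of (ii)]
Choose $\beta$ with $2<\beta<\min\{d,1+1/p\}$. Let $U_1,\dots,U_d$ be
independent Haar distributed $2$-adic integers. The \emph{level} of the bond
from $x$ in the $i$th positive direction is the $2$-adic valuation of
$x_i+U_i$. Give conductance $2^{-k(\beta-1)}$ to the bonds of level $k$.
Translations by $\Z^d$ act ergodically on $(U_1,\dots,U_d)$, and
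$\EE\mu_e^{-p}=\sum_{k\ge0}2^{-k-1+kp(\beta-1)}<\infty$.

Given the environment, the coordinates of $X$ are independent VSRWs on $\Z$.
Let $q_t(j,j')$ be the heat kernel of one of them, and let $\cE$ be its
Dirichlet form. The bonds of level at least $k$ form a progression with
difference $2^k$. So on at least one side of any site $j$, the next $L=2^k$
bonds all have level at most $k$. Their total resistance is at most
$\sum_{i\le k}2^{k-i}2^{i(\beta-1)}\le cL^{\beta-1}$. At one of their
endpoints we have $q_t(j,\cdot)\le1/L$, and the spectral theorem gives
$\cE(q_t(j,\cdot))\le q_t(j,j)/t$. Hence
\[
q_t(j,j)\le L^{-1}+c\big(L^{\beta-1}q_t(j,j)/t\big)^{1/2}.
\]
For $t\ge1$ take $L$ of order $t^{1/\beta}$. Since
$q_t(j,j')^2\le q_t(j,j)q_t(j',j')$, we get
\begin{equation}\label{oned}
q_t(j,j')\le c\,t^{-1/\beta}\qquad\text{for all }j,j'\in\Z,\ t>0.
\end{equation}

Let $T(F)$ be the total time that $X$ spends in $F$. For a cube $Q$ of side
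$s$, the mean of $T(Q)$ from any starting point is at most
$\int_0^\infty(1\wedge cs^dt^{-d/\beta})\,dt\le cs^\beta$. By the Markov
property its $m$th moment is at most $m!(cs^\beta)^m$, so
$\Pw_0(T(Q)>\lambda s^\beta)\le2e^{-c'\lambda}$. At most $c2^{n(d+1)}$ cubes
of side at most $2^n$ meet $V_n$. By the Borel--Cantelli lemma, almost surely
for large $n$ they all satisfy $T(Q)\le cn\,s(Q)^\beta$. Summing over an
optimal cover of $\Rg\cap S_n$, we obtain
\begin{equation}\label{dens}
\nu_\beta(\Rg,S_n)\ge c\,n^{-1}2^{-n\beta}\,T(S_n)\qquad\text{for all large }n.
\end{equation}

For $n\ge5$ let $\tau_n$ be the first time at which $|X|=3\cdot2^{n-3}$. The
cube $B(X_{\tau_n},2^{n-4})$ lies in $S_n$. To leave it, some coordinate must
cross the nearest bond of level at least $n-4$ on its left or on its right. By
\eqref{oned}, the expected number of crossings of these $2d$ bonds during a
time $t$ is at most $c\,2^{-n(\beta-1)}t^{1-1/\beta}$. This is less than $1/2$
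for $t=\delta2^{n\beta}$ with $\delta$ a small constant.

Let $F_n$ be the event that $X$ stays in this cube for a time
$\delta2^{n\beta}$ after $\tau_n$. It is determined by the path up to
$\tau_{n+1}$, and $\Pw_0(F_n\mid\mathcal F_{\tau_n})\ge1/2$. The martingale
series $\sum_nn^{-1}(\I_{F_n}-\Pw_0(F_n\mid\mathcal F_{\tau_n}))$ converges,
so $\sum_nn^{-1}\I_{F_n}=\infty$ almost surely. By \eqref{dens},
$m_\beta(\Rg)=\infty$, and thus $\dimh\Rg\ge\beta>2$.
\end{proof}

\section{Proof of Theorem \ref{T4}}

The treatment of the martingale $\Phi(X_t)$ is classical (see \cite{ADS,Bis}),
and we recall it briefly. The process $\theta_{X_t}\omega$ is stationary and
ergodic under $\bP$. By the ergodic theorem, almost surely
\[
t^{-1}\langle\Phi_i(X),\Phi_j(X)\rangle_t\longrightarrow
\Sigma_{ij}:=\EE\sum_{y\sim0}\mu_{0y}\Phi_i(y)\Phi_j(y).
\]
Likewise, the compensator of the sum of the squared jumps of size greater than
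$K$, divided by $t$, tends to
$\EE\sum_y\mu_{0y}|\Phi(y)|^2\I_{\{|\Phi(y)|>K\}}$. This vanishes as
$K\to\infty$, which gives the Lindeberg condition. By the martingale
functional central limit theorem \cite{He}, for almost every $\omega$ the
process $n^{-1/2}\Phi(X_{nt})$ converges under $\Pw_0^\omega$ to a Brownian
motion with covariance matrix $\Sigma$.

Let $y_i$ be the $i$th unit vector. Since $\EE\mu_e^{-1}<\infty$, convergence
of cocycles in norm implies convergence of their values at $y_i$ in
$L^1(\PP)$. Hence $\EE\chi(y_i)=0$ and $\EE\Phi(y_i)=y_i$. The Cauchy--Schwarz
inequality gives $v_i^2\le(v\cdot\Sigma v)\,\EE\mu_{0y_i}^{-1}$ for all
$v\in\R^d$, so $\Sigma$ is nondegenerate.

It remains to compare $X$ with $\Phi(X)$. By Proposition \ref{sub} and
\eqref{clock}, almost surely, for all $\ep\in(0,1/2)$ and $T>0$,
\[
\sup_{t\le nT}\frac{|X_t-\Phi(X_t)|}{\sqrt n}\le
2\ep\Big(\sup_{t\le nT}\frac{|\Phi(X_t)|}{\sqrt n}+\sqrt T\Big)
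+\frac{2C_\ep}{\sqrt n}.
\]
For almost every $\omega$, the supremum on the right is tight under
$\Pw_0^\omega$. Letting $n\to\infty$ and then $\ep\to0$, we see that the left
side tends to $0$ in $\Pw_0^\omega$-probability. This proves the theorem.
\qed

\appendix
\section{Appendix: Proof of Lemma \ref{comp}}

Only cases (I) and (T) need an argument.

(a) Choose $\ep\in(0,1)$ so small that the Bernoulli bond percolation
$\{\mu_e\ge\ep\}$ in case (I), or the Bernoulli site percolation
$\{\kappa_x\ge\sqrt\ep\}$ in case (T), is supercritical. Let $\mathcal D$ be
its infinite cluster. The bonds of an open path have conductance at least
$\ep$, so $\mathcal D\subseteq\cC$. We use the following standard property of
supercritical percolation; see \cite[Chapter 7]{Gr} and \cite{PP}. With
probability at least $1-ce^{-c'n}$, the set $\mathcal D\cap B(0,n)$ is
nonempty and any two of its points are joined by an open path in $B(0,2n)$.

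Let $\pi(x)$ be the point of $\mathcal D$ nearest to $x$, with ties broken
lexicographically. Then $\PP(\pi(0)=0)=\PP(0\in\mathcal D)>0$. For a bond $e$
oriented from $y$ to $y'$, let $n_e\ge1$ be the least integer such that
$\pi(y)$ and $\pi(y')$ are joined by an open path in $B(y,n_e)$. By the
property above, $n_e$ has an exponential tail, and so $n_e=o(|y|)$ by the
Borel--Cantelli lemma. It follows that $\pi$ is finite-to-one. It also follows
that there is a least integer $\ell_x$ such that $B(y,n_e)\subseteq B(x,\ell_xr)$
whenever $r\ge1$ and $e\subset B(x,r)$.

The Cauchy--Schwarz inequality along a self-avoiding open path gives
\[
n_e^{-2d-1}(\nabla_e\bar u)^2\le c\,n_e^{-d-1}\,\cE_{B(y,n_e)}(u).
\]
For any fixed bond $e'$, the sum of $n_e^{-d-1}$ over all $e$ with
$e'\subset B(y,n_e)$ is at most $d\sum_{v\in\Z^d}(1\vee|v|)^{-d-1}<\infty$.
Summing over $e\subset B(x,r)$ therefore proves \eqref{lower} with
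$\rho_e=c\,n_e^{2d+1}$, which is integrable.

(b) Let the cells be the connected components of the graph on $\Z^d$ formed by
the bonds with $\mu_e>T$. Then $\mu_e^*\le T$. If $\#K(0)>n$, there is a tree
through $0$ with $n$ bonds, all of conductance greater than $T$. There are at
most $c^n$ such trees. Each contains at least $n/(4d)$ pairwise disjoint
bonds, and in both cases (I) and (T) the conductances of disjoint bonds are
independent. Hence
\[
\PP(\#K(0)>n)\le c^n\,\PP(\mu_e>T)^{n/(4d)}\le2^{-n}
\]
for $T$ large enough, which proves (b). \qed

\end{document}
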